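\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\OM}{\Omega\mathcal{M}}

\begin{document}
\title{Teichm\"uller curves with a dominant zero:\\ finiteness across all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an algebraically primitive Veech surface with at least three zeros, of orders $m_1\ge m_2\ge\cdots$, satisfies $m_1\le c^{m_2}$ for an effective absolute constant $c$. Hence, for a fixed tuple $\mu$ with at least two entries, the strata $\OM_g(m,\mu)$ contain only finitely many algebraically primitive Teichm\"uller curves in all genera together.

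The proof has two parts. At a cusp, a single cylinder bounds the multiplicative rank of the limiting periods, and bounds for unit equations then control the order of every zero. A degree count on the whole Teichm\"uller curve supplies a cylinder that stays away from the largest zero.
\end{abstract}

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g\ge2$ and let $\omega\ne0$ be a holomorphic one-form on $X$. The pair $(X,\omega)$ is a \emph{Veech surface} if the derivatives of its affine automorphisms form a lattice in $\mathrm{SL}_2(\mathbf R)$. Its orbit then projects to a \emph{Teichm\"uller curve} in $\mathcal M_g$. The surface and the curve are \emph{algebraically primitive} if the trace field $F$ of the lattice has degree $g$. We write $\OM_g(m_1,\dots,m_n)$ for the stratum of forms with zeros of orders $m_1\ge\dots\ge m_n$.

Bainbridge, Habegger and M\"oller \cite{BHM} proved that there are finitely many algebraically primitive Teichm\"uller curves in genus three. Eskin, Filip and Wright \cite{EFW} extended this to each fixed genus $g\ge3$. These theorems give no information as the genus varies, and Veech's regular polygons \cite{Ve} show that the total number is infinite. Our main result is a restriction that does not depend on the genus.

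\begin{theorem}\label{thm:main}
There is an effectively computable absolute constant $c$ with the following property. If $n\ge3$ and $\OM_g(m_1,\dots,m_n)$ contains an algebraically primitive Veech surface, then
\[ m_1\le c^{\,m_2}. \]
\end{theorem}

\begin{cor}\label{cor:finite}
Fix $s\ge2$. In all genera together, there are only finitely many algebraically primitive Teichm\"uller curves generated by a form with at least three zeros, one of which has order at least $2g-2-s$.
\end{cor}

For $s=3$ this covers all the strata
\[ \OM_g(2g-4,1,1),\qquad \OM_g(2g-5,2,1),\qquad \OM_g(2g-5,1,1,1) \]
at once. Their genus three members are the strata $\OM_3(2,1,1)$ and $\OM_3(1,1,1,1)$ of \cite{BHM}. The proof of Theorem~\ref{thm:main} uses neither dynamics nor computer calculation. The corollary uses \cite{EFW} for the finitely many genera that remain.

The statement one would like is that an algebraically primitive Veech surface never has three or more zeros. We do not prove this. Theorem~\ref{thm:main} proves it when one zero is much larger than all the others. We now describe the two ingredients.

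\paragraph{One cylinder controls all zeros.}
The \emph{spine} of a periodic direction is the union of the saddle connections in that direction. For a connected component $v$ of the spine, let $\mu_v$ be the sum of the orders of the zeros on $v$. The next theorem holds in every stratum.

\begin{theorem}\label{thm:cyl}
There is an effective absolute constant $c_1$ with the following property. Suppose a cylinder on an algebraically primitive Veech surface has its two boundaries in the components $v$ and $v'$ of the spine, where $v=v'$ is allowed. Then $m_1\le c_1^{\,\mu_v+\mu_{v'}}$.
\end{theorem}

Real multiplication imposes multiplicative relations on cross-ratios at a cusp, as Bainbridge and M\"oller \cite{BM} found. We combine these relations with the torsion condition of \cite{Mo2}, and show that the relevant cross-ratios lie in a group of rank at most $\mu_v+\mu_{v'}$. A zero of high order produces more cross-ratios than such a group can accommodate.

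\paragraph{Avoiding a given zero.}
Theorem~\ref{thm:cyl} is empty if $v$ or $v'$ contains the largest zero. So we need a good direction.

\begin{theorem}\label{thm:avoid}
Let $(X,\omega)$ be an algebraically primitive Veech surface with at least three zeros, and let $z$ be one of them. Then some periodic direction has a cylinder neither of whose boundaries lies in the component of the spine containing $z$.
\end{theorem}

The proof is global. If the statement fails, two sections of powers of one line bundle on the Teichm\"uller curve give an identity and an inequality, both summed over the cusps. The identity forces equality in the inequality. This in turn forces two cylinders to have the same width, although their core curves are independent in homology.

\paragraph{Many zeros.}
Theorem~\ref{thm:cyl} also restricts strata with several large zeros. The trivial bound on the number of zeros is $n\le2g-2$.

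\begin{theorem}\label{thm:many}
There is an effective absolute constant $c_2$ such that every algebraically primitive Veech surface with $m_1\ge2$ satisfies
\[ n\le\Bigl(\frac23+\frac{c_2}{\log m_1}\Bigr)g. \]
\end{theorem}

\paragraph{Earlier work.}
McMullen \cite{McM} used the torsion condition to show that the regular decagon gives the only algebraically primitive curve in $\OM_2(1,1)$. Before \cite{EFW}, finiteness in fixed genus was proved for $\OM_g(g-1,g-1)^{\rm hyp}$ in \cite{Mo3}, for $\OM_3(3,1)$ in \cite{BM}, for the minimal strata in odd prime genus in \cite{MW}, and for all of genus three in \cite{BHM}. Winsor \cite{Wi} classified the algebraically primitive curves in $\OM_3(2,2)^{\rm hyp}$. Lee \cite{Le1} recently classified those in $\OM_g(g-1,g-1)^{\rm hyp}$ for all $g\ge3$, and treats $\OM_g(2g-2)^{\rm hyp}$ in \cite{Le2}. Lee's results are the closest to ours in that the genus is unrestricted. They concern hyperelliptic components with one or two zeros, where the Harder--Narasimhan filtration of the Hodge bundle is known \cite{YZ}. We do not use this filtration.

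\section{A counting theorem in multiplicative groups}

The \emph{rank} of an abelian group $U$ is $\dim_\Q U\otimes\Q$. Its torsion subgroup may be infinite. In this section we prove the following.

\begin{theorem}\label{thm:count}
There is an effective absolute constant $c_0$ with the following property. Let $U\subset\C^*$ be a subgroup of rank at most $\rho$ and let $\cP\subset\C^4$ be finite. Suppose that for each $p\in\cP$ there are polynomials $A_p,B_p$ of degree at most four such that
\begin{enumerate}
\item[(i)] $B_p$ has no zero in $\cP$,
\item[(ii)] $A_p(p)=0$,
\item[(iii)] $A_p(q)/B_p(q)\in U$ for all $q\in\cP\setminus\{p\}$.
\end{enumerate}
Then $|\cP|\le c_0^{\,\rho+1}$.
\end{theorem}

As in Laurent's work \cite{La}, we reduce polynomial equations to linear ones. A solution of a linear equation is \emph{non-degenerate} if no nonempty subsum of its left-hand side vanishes.

\begin{theorem}[{Evertse--Schlickewei--Schmidt \cite[Theorem 1.1]{ESS}}]\label{thm:ESS}
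Let $a_1,\dots,a_j\in\C^*$. In a subgroup of $(\C^*)^j$ of rank $r$, the equation $a_1x_1+\dots+a_jx_j=1$ has at most $\exp\bigl((6j)^{3j}(r+1)\bigr)$ non-degenerate solutions.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We show by induction on $s$ that an irreducible variety $Z\subset\C^4$ of dimension $s$ and degree at most $D$ contains at most $c(s,D)^{\rho+1}$ points of $\cP$. The theorem is the case $Z=\C^4$. The case $s=0$ is trivial. Below, ``bounded'' means effectively bounded in terms of $D$.

Let $s\ge1$. We may assume that $Z$ contains distinct points $p_0,\dots,p_s$ of $\cP$. Write $A_i,B_i$ for their polynomials and put $\phi_i=A_i/B_i$. The closure of the image of $Z$ under $\phi=(\phi_0,\dots,\phi_s)$ is a proper subvariety of $\C^{s+1}$. It has bounded degree by B\'ezout's theorem, so a nonzero polynomial $G$ of bounded degree vanishes on it.

Let $q\in\cP\cap Z$ be different from all $p_i$. Then $\phi(q)\in U^{s+1}$ and $G(\phi(q))=0$. Among the terms of $G$, choose a minimal nonempty set whose sum vanishes at $\phi(q)$. It has at least two elements. Dividing by one of them gives a non-degenerate solution, with coordinates in $U$, of one of boundedly many linear equations in boundedly many unknowns. By Theorem~\ref{thm:ESS}, the point $q$ satisfies one of a list of at most $c'(D)^{\rho+1}$ equations
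\[ \phi_0^{a_0}\cdots\phi_s^{a_s}=b, \]
where $a\in\Z^{s+1}$ is nonzero and bounded, and $b\in\C^*$. The list does not depend on $q$.

Clearing denominators in such an equation gives the polynomial
\[ \prod_{a_i>0}A_i^{a_i}\prod_{a_i<0}B_i^{-a_i}-b\prod_{a_i>0}B_i^{a_i}\prod_{a_i<0}A_i^{-a_i}. \]
If $a_i\ne0$, exactly one of its two terms vanishes at $p_i$. So the polynomial is not identically zero on $Z$. By B\'ezout's theorem, its zero set in $Z$ has boundedly many irreducible components, each of dimension $s-1$ and bounded degree. Applying the induction hypothesis to all of them completes the proof.
\end{proof}

We also need a well-known statement in rank zero.

\begin{lemma}\label{lem:roots}
There is an effective absolute constant $n_0\ge2$ with the following property. Let $u,u'$ be functions of degree one on $\PP^1$ whose zeros and poles are four distinct points. Then there are at most $n_0$ points at which $u$ and $u'$ are both roots of unity.
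\end{lemma}

\begin{proof}
There is a relation $a_1uu'+a_2u+a_3u'+a_4=0$. All four coefficients are nonzero because the four points are distinct. Theorem~\ref{thm:ESS} bounds the number of solutions in roots of unity at which no proper subsum vanishes. At any other solution, a sum of two terms vanishes. Each of the six such sums prescribes the value of one of $u,u',uu',u/u'$, and these are nonconstant functions of degree at most two.
\end{proof}

\section{Background on Teichm\"uller curves}

From now on $(X,\omega)$ is an algebraically primitive Veech surface with zeros $z_1,\dots,z_n$. For the facts recalled here, see \cite[\S3, \S7]{BHM} and \cite[\S4]{CM}.

\paragraph{The family.}
Let $C$ be a suitable finite unramified cover of the Teichm\"uller curve. Over its compactification there is a family of stable curves $\cX\to\overline C$, smooth over $C$. The zeros of $\omega$ define disjoint sections $D_1,\dots,D_n$, which avoid the nodes. The generating forms span a line bundle $\mathcal L$ of positive degree on $\overline C$. Let $K_i$ be the conormal bundle of $D_i$. Taking the leading coefficient of $\omega$ along $D_i$ gives $\mathcal L\cong K_i^{m_i+1}$, so
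\begin{equation}\label{eq:pos}
\deg K_i>0.
\end{equation}

We use two theorems of M\"oller.

\begin{theorem}[\cite{Mo1,Mo2}]\label{thm:Mo}
The family of Jacobians over $C$ has real multiplication by $F$, with the generating forms as eigenforms. In particular, $F$ acts on the rational homology of the fibers, self-adjointly for the intersection form and commuting with the monodromy. Moreover, each difference $D_i-D_j$ is a torsion section of the family of Jacobians.
\end{theorem}

\paragraph{Cusps and dual graphs.}
Each cusp of $C$ comes from a periodic direction, and every direction of a cylinder arises in this way \cite{Ve}. The fiber over the cusp is obtained by making all cylinders in that direction infinitely long. Let $\Gamma$ be its dual graph. Its vertices are the components of the spine and its edges are the cylinders.

We write $Y_v$ for the normalization of the component belonging to a vertex $v$, and $d_v$ for the valence of $v$. A half-edge $h$ at $v$ marks a point $x_h\in Y_v$, and $\bar h$ is the other half of the same edge. The limit of $\omega$ has a simple pole at $x_h$. Up to a common factor, its residue $r_h$ is plus or minus the width of the cylinder.

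Let $t$ be a local coordinate at the cusp, with fibers $X_t$. Near the node belonging to $h$, the family has an equation
\[ \xi\xi'=t^{\ell_h},\qquad \ell_h=\ell_{\bar h}\ge1, \]
where $\xi$ and $\xi'$ restrict to local coordinates at $x_h$ and $x_{\bar h}$. We call the corresponding annulus in $X_t$ a \emph{neck}. Let $\gamma_h$ be its core curve, oriented as a positive loop around $x_h$.

Two half-edges at $v$ belong to the same \emph{part} if they enter the same connected component of the topological space $\Gamma\setminus\{v\}$. Two distinct half-edges in one part lie on a common \emph{circuit}, that is, a simple closed path in $\Gamma$.

\begin{lemma}\label{lem:cusp}
At every cusp the following hold.
\begin{enumerate}
\item[(a)] Each $Y_v$ is rational and $d_v=\mu_v+2$. The space $H=H_1(\Gamma,\Q)$ is a one-dimensional vector space over $F$.
\item[(b)] No edge separates $\Gamma$. Hence each part has at least two elements.
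\item[(c)] If $v$ has only one part, then $r_h\ne\pm r_{h'}$ for distinct half-edges $h,h'$ at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W\subset H_1(X_t,\Q)$ be the span of the $\gamma_h$. It is the image of $T-1$, where $T$ is the monodromy around the cusp, a positive multitwist. So $W$ is a nonzero isotropic $F$-subspace, and $\dim_\Q W=g$. Therefore $\Gamma$ has first Betti number $g$, all $Y_v$ are rational, and $H=H_1(X_t,\Q)/W$. Counting the zeros and poles of $\omega$ on $Y_v$ completes (a).

A separating edge would have $r_h=0$, which proves (b).

For (c), the period map of $\omega$ on $W$ is $F$-linear and nonzero, hence injective. So $r_h=\pm r_{h'}$ implies $\gamma_h=\pm\gamma_{h'}$ in homology. Since $d_v\ge3$, there is a third half-edge $h''$ at $v$. A lift of a circuit through $h$ and $h''$ crosses $\gamma_h$ once and misses $\gamma_{h'}$, a contradiction.
\end{proof}

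\section{Cylinders and multiplicative rank}

In this section we fix a cusp and prove Theorem~\ref{thm:cyl}.

\paragraph{Limiting periods.}
We regard $f\in H$ as a function on half-edges, where $f(h)$ is the flow leaving the vertex through $h$. Let $\eta_f(t)$ be the holomorphic form on $X_t$ with period $2\pi i f(h)$ on each $\gamma_h$. These forms extend holomorphically to stable forms at $t=0$. If $f$ is integral, the limit on $Y_v$ is $du_{f,v}/u_{f,v}$, where $u_{f,v}$ is a rational function with divisor $\sum_{h\text{ at }v}f(h)x_h$.

Let $t$ vary in a slit disc, and let $\delta$ be a homology class on $X_t$ relative to the zeros. Write $\delta(h)$ for the signed number of times $\delta$ crosses the neck from $h$ to $\bar h$. Put
\[ \langle f,\delta\rangle=\sum_{\text{edges }\{h,\bar h\}}\ell_h\,f(h)\,\delta(h). \]
The same formula defines a positive definite form on $H$.

\begin{lemma}\label{lem:Q}
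For integral $f$ and $\delta$ there is $Q(f,\delta)\in\C^*$ with
\[ \exp\int_\delta\eta_f(t)=t^{\langle f,\delta\rangle}\bigl(Q(f,\delta)+O(t)\bigr). \]
If $\delta$ is a path that crosses no neck on which $f$ is nonzero, then
\begin{equation}\label{eq:Q}
Q(f,\delta)=\prod\frac{u_{f,v}(b)}{u_{f,v}(a)}.
\end{equation}
The product runs over the passages of $\delta$ through components $Y_v$, and $a,b\in Y_v$ are the initial and final points of the passage.
\end{lemma}

\begin{proof}
On a neck we have
\[ \eta_f=\Bigl(f(h)+\sum_{j\ge1}a_j(t)\xi^j+\sum_{j\ge1}b_j(t)\xi'^j\Bigr)\frac{d\xi}{\xi} \]
with holomorphic $a_j,b_j$. The integral from $\xi=\epsilon$ to $\xi'=\epsilon$ is $\ell_hf(h)\log t$ plus a holomorphic function of $t$. If $f(h)=0$, its limit is the integral of $\eta_f(0)$ along the two branches of the node. The integrals over the parts of $\delta$ outside the necks are holomorphic in $t$. Both claims follow.
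\end{proof}

We extend $Q$ bilinearly to rational classes, with values in the $\Q$-vector space $\C^*\otimes\Q$. This space is $\C^*$ modulo roots of unity, and we write it multiplicatively. Since $Q(f,\gamma_h)=1$, the restriction of $Q$ to absolute classes descends to $H\times H$.

\begin{lemma}\label{lem:rel}
\begin{enumerate}
\item[(a)] For each relative class $\delta$ there is $\hat\delta\in H$ such that $\langle f,\delta\rangle=\langle f,\hat\delta\rangle$ and $Q(f,\delta)=Q(f,\hat\delta)$ for all $f\in H$.
\item[(b)] For $\alpha\in F$ and $f,f'\in H$, we have $\langle\alpha f,f'\rangle=\langle f,\alpha f'\rangle$ and $Q(\alpha f,f')=Q(f,\alpha f')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $t$ there is a unique class in $H_1(X_t,\mathbf R)$ on which every holomorphic form has the same period as on $\delta$. It depends continuously on $t$. It is rational by the torsion statement of Theorem~\ref{thm:Mo}, and hence constant. Its image $\hat\delta\in H$ satisfies (a) by Lemma~\ref{lem:Q}.

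The periods of $\eta_f$ on $W$ are a fixed multiple of the intersection numbers with $f$. Self-adjointness therefore gives $\alpha^*\eta_f=\eta_{\alpha f}$. So $\int_{\alpha\delta}\eta_f=\int_\delta\eta_{\alpha f}$ for every absolute class $\delta$, and (b) follows from Lemma~\ref{lem:Q}.
\end{proof}

The first assertion of the next corollary is due to Bainbridge, Habegger and M\"oller \cite[\S9]{BHM}.

\begin{cor}\label{cor:zeros}
If $Y_v$ contains at least three zeros, then each part at $v$ has exactly two elements. No component contains more than $n_0$ zeros.
\end{cor}

\begin{proof}
Let $\delta$ join two zeros inside $Y_v$. Then $\langle\,\cdot\,,\delta\rangle=0$, so $\hat\delta=0$. Let $h,h'$ lie in one part, and apply \eqref{eq:Q} to a circuit through them. Choose the coordinate $z$ on $Y_v$ so that one zero is at $\infty$. We find that $(z-x_h)/(z-x_{h'})$ is a root of unity at every zero on $Y_v$.

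Suppose there are zeros at $\infty$, $0$ and $1$. The points of one part then lie on a circle centered at $0$ and on a circle centered at $1$, so there are at most two. As $d_v\ge5$, there are at least two parts. Lemma~\ref{lem:roots}, applied to the functions of two parts, bounds the number of zeros.
\end{proof}

\paragraph{The rank bound.}
The next proposition is where a single cylinder controls the whole cusp.

\begin{prop}\label{prop:rank}
Suppose $\Gamma$ has an edge with endpoints $v,v'$. Then the elements $Q(f,f')$, for $f,f'\in H$ with $\langle f,f'\rangle=0$, span a subspace of $\C^*\otimes\Q$ of dimension at most $\mu_v+\mu_{v'}$.
\end{prop}

\begin{proof}
Let $\{h,\bar h\}$ be the edge. Let $\delta$ run from a zero on $Y_v$ through its neck to a zero on $Y_{v'}$, crossing no other neck. Then $\langle f,\hat\delta\rangle=\ell_hf(h)$ for all $f\in H$. The edge does not separate $\Gamma$, so $\hat\delta\ne0$ and $H=F\hat\delta$.

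Let $\langle f,f'\rangle=0$ and write $f'=\alpha\hat\delta$. By Lemma~\ref{lem:rel},
\[ Q(f,f')=Q(\alpha f,\delta)\qquad\text{and}\qquad \ell_h\cdot(\alpha f)(h)=\langle f,f'\rangle=0. \]
So $Q(f,f')$ lies in the image of the linear map $Q(\,\cdot\,,\delta)$ on $\{f''\in H: f''(h)=0\}$. By \eqref{eq:Q}, this map depends only on the values of $f''$ at $v$ and at $v'$. The values at $v$ sum to zero and vanish at $h$, so they vary in a space of dimension at most $d_v-2=\mu_v$. The same holds at $v'$.
\end{proof}

\paragraph{Circuits through a vertex.}
To apply Theorem~\ref{thm:count} we need many circuits that meet each other in few vertices.

\begin{lemma}\label{lem:graph}
Through each vertex $w$ there are $b\ge\sqrt{d_w/3}$ edge-disjoint circuits with one of the following properties. Either any two of them meet only in $w$, or there is a vertex $w'\ne w$ such that any two meet exactly in $\{w,w'\}$.
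\end{lemma}

\begin{proof}
Subdivide each loop at $w$ by a midpoint. Delete $w$ and its edges, and choose a rooted spanning tree in each remaining component. The half-edges of a part $S$ lead to vertices of one of these trees. Discard one half-edge if $|S|$ is odd. Pair the others so that the connecting paths in the tree have minimal total length. A path may consist of a single vertex.

These paths are edge-disjoint: if two shared an edge, pairing the endpoints on the same side of that edge would reduce the length. So any two meet in at most one vertex. Since $|S|\ge2$, there are at least $d_w/3$ paths in all, and they close up to edge-disjoint circuits through $w$.

Let $b$ be the largest size of a set of these paths that are pairwise disjoint or have a common vertex. Call the vertex of a path nearest to the root its \emph{top}. Choose a path whose top is farthest from its root. Every path meeting it contains that top, so at most $b$ paths meet it, counting itself. Remove them and repeat. The chosen paths are pairwise disjoint, so the process stops after at most $b$ steps. Hence $d_w/3\le b^2$. An added midpoint lies on only one path, so it is never a common vertex of two paths.
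\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
Consider a cusp given by the direction of the cylinder, and put $\rho=\mu_v+\mu_{v'}$. Let $U\subset\C^*$ be the preimage of the subspace in Proposition~\ref{prop:rank}. It has rank at most $\rho$. Let $w$ be the vertex containing $z_1$, and let $f_1,\dots,f_b$ be the circuits of Lemma~\ref{lem:graph}, with arbitrary orientations. They are edge-disjoint, so $Q(f_i,f_j)\in U$ for $i\ne j$.

Suppose we are in the second case of the lemma. Let $f_j$ enter $Y_w$ at $y_j$ and leave at $x_j$, and define $y'_j,x'_j\in Y_{w'}$ in the same way. On each component these $2b$ points are distinct, and we choose coordinates in which they are finite. Put $p_j=(x_j,y_j,x'_j,y'_j)$. By \eqref{eq:Q}, for $i\ne j$ the number $Q(f_i,f_j)$ is the value at $p_j$ of
\[ \frac{(x-x_i)(y-y_i)\,(x'-x'_i)(y'-y'_i)}{(x-y_i)(y-x_i)\,(x'-y'_i)(y'-x'_i)}. \]
The numerator vanishes at $p_i$, and the denominator vanishes at none of $p_1,\dots,p_b$. In the first case of the lemma, omit the primed factors and take $p_j=(x_j,y_j,0,0)$.

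In both cases Theorem~\ref{thm:count} gives $b\le c_0^{\rho+1}$. Therefore
\[ m_1<d_w\le3b^2\le(3c_0^4)^\rho.\qedhere \]
\end{proof}

\section{Torsion and star-shaped cusps}

In this section we prove Theorem~\ref{thm:avoid}. The ordering of the zeros plays no role here, so we let $z_1$ be the given zero and $z_2,z_3$ any two others.

\paragraph{Orders of vanishing at a cusp.}
Let $\theta\ne0$ be a rational function on $\cX$ and fix a cusp. Let $o(v)$ be the order of $\theta$ along the component $v$. Let $\theta_v$ be the nonzero rational function on $Y_v$ obtained by restricting $t^{-o(v)}\theta$, and let $s(h)$ be the order of $\theta_v$ at $x_h$. The following slope inequality is standard.

\begin{lemma}\label{lem:slope}
Suppose the poles of $\theta$ lie in fibers and in the sections $D_i$. Let $h$ be at $v$ and $\bar h$ at $v'$. Then
\begin{equation}\label{eq:slope}
\ell_h\,s(h)\ge o(v')-o(v).
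\end{equation}
If equality holds, the coefficient of $\xi^{s(h)}$ in $\theta_v$ equals that of $\xi'^{-s(h)}$ in $\theta_{v'}$. If the zeros of $\theta$ also lie in fibers and in the $D_i$, equality holds for every $h$.
\end{lemma}

\begin{proof}
Near the node, $\theta$ becomes holomorphic after multiplication by a power of $t$. So it has an expansion
\[ \theta=\sum_{j\in\Z}a_j(t)\,\xi^j=\sum_{j\in\Z}a_j(t)\,t^{j\ell_h}\,\xi'^{-j}. \]
For $j=s(h)$, the function $a_j$ has order exactly $o(v)$, and $a_jt^{j\ell_h}$ has order at least $o(v')$. This proves the first two claims. For the last one, apply \eqref{eq:slope} to $1/\theta$ as well.
\end{proof}

For the rest of the section we suppose that Theorem~\ref{thm:avoid} fails. Then, at every cusp, every edge is incident to the vertex $w$ containing $z_1$. We call the other vertices \emph{outer}. All edges at an outer vertex $v$ lead to $w$. So $v$ has only one part, of size $d_v\ge3$, and it contains at most two zeros by Corollary~\ref{cor:zeros}. Put
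\[ R_v=\Bigl(\sum_{h\text{ at }v}\frac1{\ell_h}\Bigr)^{-1}. \]
Call a cusp $p$ \emph{special} if $z_2$ and $z_3$ lie on the same outer vertex. We denote that vertex by $v(p)$.

By Theorem~\ref{thm:Mo}, there are an integer $N\ge1$ and rational functions $\psi,\phi$ on $\cX$ whose divisors on the generic fiber are
\[ (\psi)=N(D_1-D_3),\qquad(\phi)=N(D_2-D_3). \]
Multiplying by functions on the base, we arrange that $\psi=1$ on $D_2$ and $\phi=1$ on $D_1$. Then $\psi$ has order zero along every fiber component that meets $D_2$. Likewise $\phi$ has order zero along every fiber component that meets $D_1$.

\paragraph{An identity.}
The next proposition expresses the vanishing of a N\'eron--Tate height pairing in terms of resistances, as in \cite{Zh}. Electrical networks at a single cusp of a Teichm\"uller curve appear in \cite[\S7]{BHM}.

\begin{prop}\label{prop:id}
We have $\deg K_1=\sum_{p\text{ special}}R_{v(p)}$. In particular, there is a special cusp.
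\end{prop}

\begin{proof}
The leading coefficient of $\psi$ along $D_1$ is a rational section of $K_1^N$. It has no zeros or poles on $C$, and its order at a cusp is $o(w)$.

Let $v$ be an outer vertex. Since the divisor of $\psi_v$ has degree zero, $\sum_{h\text{ at }v}s(h)$ equals $N$ if $z_3\in Y_v$ and $0$ otherwise. Equality in \eqref{eq:slope} gives
\begin{equation}\label{eq:psi}
o(w)-o(v)=\begin{cases}NR_v&\text{if }z_3\in Y_v,\\0&\text{otherwise.}\end{cases}
\end{equation}
The order $o$ is zero at the vertex containing $z_2$. So $o(w)=NR_{v(p)}$ at a special cusp $p$, and $o(w)=0$ at every other cusp. Summing over the cusps gives the formula. The last claim follows from \eqref{eq:pos}.
\end{proof}

\paragraph{An inequality.}
Put $\theta=\phi-1$, and let $k\ge1$ be its order of vanishing along $D_1$.

\begin{lemma}\label{lem:local}
Let $p$ be a special cusp and $v=v(p)$. Let $a_p$ be the order of $\theta$ along $Y_w$.
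\begin{enumerate}
\item[(a)] There is a coordinate $z$ on $Y_v$, with $z_2=0$ and $z_3=\infty$, such that $\theta$ restricts to $z^N-1$. Each $x_h\in Y_v$ is an $N$-th root of unity.
\item[(b)] We have $a_p\ge kR_v$.
\item[(c)] If $a_p=kR_v$, then $\ell_h=a_p$ for all $h$ at $v$, and $\theta_w$ has divisor
\[ d_v\,z_1-\sum_{h\text{ at }v}x_{\bar h}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
First apply Lemma~\ref{lem:slope} to $\phi$. At every outer vertex the numbers $s(h)$ sum to zero. As in \eqref{eq:psi}, it follows that $\phi$ has order zero along all components, and so all $s(h)$ vanish. Thus $\phi_w$ has no zeros or poles, and $\phi_w=1$. In a suitable coordinate $\phi_v=z^N$. Its value at $x_h$ equals $\phi_w(x_{\bar h})=1$. This proves (a).

Now let $o$ and $s$ refer to $\theta$, so that $o(v)=0$ and $o(w)=a_p\ge1$. The function $\theta_w$ can have poles only at nodes. We examine the three kinds of edges at $w$.

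At both ends of a loop, \eqref{eq:slope} gives $s\ge0$.

Let $v'\ne v$ be an outer vertex. The function $\theta_{v'}$ has no poles away from the nodes, so $\sum_{h\text{ at }v'}s(h)\le0$. By \eqref{eq:slope} this forces $o(v')\ge o(w)$. Applying \eqref{eq:slope} to $\bar h$ then gives $s(\bar h)\ge0$ for every $h$ at $v'$.

Finally, for $h$ at $v$ we have $s(\bar h)\ge-a_p/\ell_h$.

So the only possible poles of $\theta_w$ are the points $x_{\bar h}$ with $h$ at $v$, of order at most $a_p/\ell_h$. On the other hand, $\theta_w$ vanishes at $z_1$ to order at least $k$. Hence
\[ k\le\deg\theta_w\le\sum_{h\text{ at }v}\frac{a_p}{\ell_h}=\frac{a_p}{R_v}, \]
which is (b).

Suppose equality holds. Then $z_1$ is the only zero of $\theta_w$, and each $x_{\bar h}$ is a pole of order exactly $a_p/\ell_h$. In particular $a_p/\ell_h$ is a positive integer. By (a) we have $s(h)=1$, so \eqref{eq:slope} gives $\ell_h\ge a_p$. Thus $\ell_h=a_p$, and (c) follows.
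\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
The function $\theta$ is regular in a neighborhood of $D_1$. Its leading coefficient along $D_1$ is therefore a nonzero holomorphic section of $K_1^k$. This section vanishes to order at least $a_p$ at each special cusp $p$. By Lemma~\ref{lem:local}(b) and Proposition~\ref{prop:id},
\[ k\deg K_1\ \ge\sum_{p\text{ special}}a_p\ \ge\ k\sum_{p\text{ special}}R_{v(p)}\ =\ k\deg K_1. \]
So $a_p=kR_{v(p)}$ at every special cusp. Fix one, and write $v=v(p)$.

By Lemma~\ref{lem:local}(c), all edges at $v$ have the same $\ell_h$. By \eqref{eq:psi} and equality in \eqref{eq:slope}, the function $\psi_v$ has a zero of order $q=N/d_v$ at each $x_h$. In particular $q$ is an integer. The function $\psi_w$ has a pole of order $q$ at each $x_{\bar h}$, a zero of order $N$ at $z_1$, and no other zeros or poles. Comparing divisors, we obtain
\[ \psi_w=\text{const}\cdot\theta_w^{\,q},\qquad \psi_v=\text{const}\cdot P(z)^q,\qquad\text{where } P(z)=\prod_{h\text{ at }v}(z-x_h). \]

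For $h$ at $v$, equality holds in \eqref{eq:slope} for $\psi$. It also holds for $\theta$, because $s(h)=1$ and $\ell_h=a_p$. So the leading coefficients of both functions match across the node, and
\[ (\psi_v/\theta_v^{\,q})(x_h)=(\psi_w/\theta_w^{\,q})(x_{\bar h}). \]
The right-hand side does not depend on $h$. Since $\theta_v=z^N-1$, the number
\[ \bigl(P'(x_h)/(Nx_h^{N-1})\bigr)^q \]
does not depend on $h$ either. As $|x_h|=1$, all the $P'(x_h)$ have the same absolute value.

The only zeros of $\omega$ on $Y_v$ are $z_2$ and $z_3$. So $\omega$ restricts to a multiple of $z^{m_2}dz/P(z)$, and its residues $r_h$ at $v$ all have the same absolute value. Their ratios are real, so they agree up to sign. This contradicts Lemma~\ref{lem:cusp}(c).
\end{proof}

\section{Finiteness across all genera}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:avoid} to a zero $z_1$ of largest order. We obtain a cylinder with boundaries in components $v,v'$ of the spine that do not contain $z_1$. By Corollary~\ref{cor:zeros}, both $\mu_v$ and $\mu_{v'}$ are at most $n_0m_2$. Theorem~\ref{thm:cyl} gives $m_1\le c_1^{2n_0m_2}$, so we may take $c=c_1^{2n_0}$.
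\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
The hypothesis gives $m_2+\dots+m_n\le s$. By Theorem~\ref{thm:main} we have $2g-2\le c^s+s$, and $g\ge3$ because $n\ge3$. In each fixed genus, only finitely many Teichm\"uller curves have a trace field of degree greater than two \cite{EFW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Fix a cusp and put $T=\log m_1/(2\log c_1)$. Call a vertex \emph{light} if $\mu_v<T$ and \emph{heavy} otherwise. The number $b$ of heavy vertices is at most $2g/T$. By Theorem~\ref{thm:cyl}, every edge has a heavy endpoint. The number of edges is $g-1$ plus the number of vertices, so
\[ \sum_{v\text{ light}}(d_v-1)\le g-1+b. \]
A vertex with one zero has $d_v\ge3$, and a vertex with two zeros has $d_v\ge4$. In both cases the number of zeros is at most $\frac23(d_v-1)$. So the light vertices with at most two zeros carry at most $\frac23(g+b)$ zeros in total.

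A light vertex with three or more zeros has several parts, by Corollary~\ref{cor:zeros}, and all its neighbors are heavy. Delete these vertices one at a time, together with their edges. Each deletion increases the number of connected components. At the end, every component contains a heavy vertex. So there are fewer than $b$ such vertices. Together with the heavy vertices they carry at most $2n_0b$ zeros. Hence
\[ n\le\tfrac23g+\bigl(\tfrac23+2n_0\bigr)b, \]
and the theorem follows from $b\le4g\log c_1/\log m_1$.
\end{proof}

\end{document}
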